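# Doubly periodic gravity water waves with vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the existence of smooth, small amplitude, doubly periodic steady waves on a three-dimensional ocean of finite depth, with nonzero vorticity and without surface tension. The velocity is a Beltrami field. The waves bifurcate from almost every two-mode bifurcation point on the principal branch of the dispersion relation, and their amplitudes fill a set of density one at the origin. Such waves were known to exist with surface tension. Without it, small divisors appear and only approximate solutions were available. We straighten the flow on the free surface and use the sublinear dispersion to reduce the linearized operator to constant coefficients, up to remainders of any order. Very weak non-resonance conditions then suffice for a Nash-Moser scheme, and we verify them by moving the period lattice.

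*Keywords:* Water waves, vorticity, Beltrami flows, small divisors, Nash-Moser theory.

## 1 Introduction

We consider steady flows of an ideal fluid in the region $-h<z<\eta(x)$, $x\in\mathbb R^2$, with gravity normalized to $1$. A divergence free field $u=(u_H,u_3)$ with $\operatorname{curl}u=\alpha u$, $\alpha\in\mathbb R$, solves the Euler equations with pressure $\text{const}-\frac12|u|^2-z$. For these *Beltrami flows* the pure gravity water wave problem is

$$
\begin{cases}
\operatorname{curl}u=\alpha u,\quad \operatorname{div}u=0 & \text{in } -h<z<\eta(x),\\
u_3=0&\text{at } z=-h,\\
u_3=u_H\cdot\nabla\eta,\quad \tfrac12|u|^2+\eta=\text{const}&\text{at } z=\eta(x).
\end{cases}\tag{1.1}
$$

Write $c^\perp:=(-c_2,c_1)$. For each $c\in\mathbb R^2$ there is a laminar solution $\eta=0$, $u=(c\cos\alpha z-c^\perp\sin\alpha z,\,0)$. Let $m(c):=\int_{-h}^0u_H\,dz$ be its flux. Throughout the paper we assume

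$$\alpha h\notin 2\pi\mathbb Z\setminus\{0\},\tag{1.2}$$

which means that $c\mapsto m(c)$ is invertible. We look for doubly periodic solutions such that

$$\eta \text{ is even with zero mean},\qquad \text{the mean of }\int_{-h}^{\eta}u_H\,dz\ \text{ is } m(c).\tag{1.3}$$

### 1.1 Main result

The mode $\cos(k\cdot x)$ solves the equations linearized at a laminar flow exactly when

$$\rho(c,k):=1-\kappa(|k|)\frac{(c\cdot k)^2}{|k|^2}+\alpha\frac{(c\cdot k)(c\cdot k^\perp)}{|k|^2}=0,\tag{1.4}$$

where $\kappa(r):=s\coth(hs)$, $s^2=r^2-\alpha^2$. The function $\kappa$ is analytic, with $\kappa'>0$, for $r>r_*:=(\alpha^2-\pi^2/h^2)_+^{1/2}$. Define

$$\mathcal P:=\big\{(c,k_1,k_2):\ \rho(c,k_i)=0,\ |k_i|>r_*,\ c\cdot k_i>0,\ \det(k_1,k_2)>0\big\}.$$

The last two conditions only fix the signs and the order of the wave vectors. If $|\alpha|h\le\pi$ then $r_*=0$, and $\mathcal P$ describes all bifurcation points with two independent wave vectors. We show in Section 3 that $\mathcal P$ is a connected four-dimensional analytic manifold.

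**Theorem 1.1 (Gravity waves on Beltrami flows).** *Let $h>0$ and $\alpha\in\mathbb R$ satisfy (1.2). For almost every $(c_0,k_1,k_2)\in\mathcal P$ there is a Borel set $\mathcal A\subset(\mathbb R\setminus\{0\})^2$, of Lebesgue density one at the origin, with the following property. For every $A\in\mathcal A$, problem (1.1), (1.3) has a $C^\infty$ solution, $2\pi$-periodic in $k_1\cdot x$ and in $k_2\cdot x$, with*

$$\eta(x)=A_1\cos(k_1\cdot x)+A_2\cos(k_2\cdot x)+r(x),\qquad \|r\|_{C^2}\le|A|^{5/4},\qquad |c-c_0|\le|A|^{1/4},$$

*where $r$ is orthogonal to both cosines. The motion of the particles on the free surface is smoothly conjugate to a Diophantine linear flow.*

Some comments are in order.

1. The waves depend on both horizontal variables, since $A_1A_2\ne0$ and $k_1,k_2$ are independent. Their vorticity is $\alpha u$, and $\alpha$ need not be small.
2. The depth, the constant $\alpha$ and the lattice are fixed along the family. Only $c$ and the Bernoulli constant vary with $A$.
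3. We make no claim about the exceptional amplitudes, or about stability.

**Literature on three-dimensional steady waves.** Irrotational doubly periodic waves with surface tension were constructed by Reeder-Shinbrot [RS] and Craig-Nicholls [CN]. The irrotational pure gravity problem has small divisors. It was solved in infinite depth by Iooss-Plotnikov [IP1], [IP2]. Feola-Montalto-Terracina [FMT] obtained irrotational quasi-periodic traveling waves for most finite depths.

With vorticity there are obstructions, both for constant vorticity [W] and near shear flows [SVWW]. The existence results for doubly periodic rotational waves all use surface tension. Lokharu-Seth-Wahlén [LSW] treated Beltrami flows, Hilder-To-Wahlén [HTW] continued these waves globally, and Seth-Varholm-Wahlén [SVW] treated symmetric waves with small vorticity. For the pure gravity problem (1.1), Groves-Nilsson-Pasquali-Wahlén [GNPW] constructed approximate solutions, using the formulation of [GH]. To our knowledge, Theorem 1.1 gives the first exact three-dimensional doubly periodic pure gravity waves with vorticity.

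### 1.2 Ideas of the proof

There are three difficulties.

(i) The values of $\rho$ on the lattice typically accumulate at zero, in the region $|c\cdot k|\sim|k|^{1/2}$.

(ii) In that region, the variable surface velocity is a singular perturbation of $c\cdot\nabla$.

(iii) There is no velocity potential. Reflections change the sign of $\alpha$, so no symmetry forces the surface streamlines to be closed.

**Straightening and reduction.** We use the main idea of Baldi-Berti-Haus-Montalto [BBHM], developed there for two-dimensional irrotational standing waves. One first conjugates the transport field to a constant one, $\omega\cdot\partial_\theta$. Because the dispersion is sublinear, commutators with this field dominate the homological equations. The variable coefficients can then be removed to any order, and this compensates for non-resonance conditions that lose many derivatives. Here the role of time is played by the motion along the surface streamlines. For irrotational three-dimensional waves, related reductions appear in [IP2] and [FMT].

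**Inversion of the linearized operator.** We express the linearized operator through a boundary operator acting on vector fields, a variant of those in [GH], [GNPW]. At fixed flux it is symmetric. Its Galerkin truncations are inverted in $L^2$ by eigenvalue variation, as in [BB]. We vary the lattice along curves on which the direction of $\omega$ is constant.

The reduction is used only to construct a frequency cut-off that almost commutes with the operator. This shows that the $L^2$ inverse preserves frequency localization, a property that replaces tame estimates. The straightening is an unknown of the Newton scheme, and we use approximate inverses in the sense of Zehnder [Z].

**Notation.** $\mathbb T^2:=(\mathbb R/2\pi\mathbb Z)^2$ has normalized measure, $\langle f\rangle$ is the mean and $\|\cdot\|_s$ is the $C^s$ norm. We set $\mathbf e_j:=e^{\mathrm ij\cdot\theta}$ and $\partial_\omega:=\omega\cdot\partial_\theta$, and $\Pi_L$ is the projector on the modes $|j|\le L$. The matrix with rows $k_1,k_2$ is $\Gamma$. We write $|\Gamma|:=\det\Gamma$, $\theta=\Gamma x$ and $k(j):=\Gamma^Tj$.

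## 2 Functional setting

### 2.1 Function spaces

We work with families of functions indexed by a set of data, each datum containing a large number $K$. The symbol $\lesssim$ denotes an inequality whose constant does not depend on the datum. Borrowing Colombeau's terminology, we call a family $f$ *moderate* if each $\|f\|_s$ is bounded by a power of $K$. It is *negligible* if $\|f\|_s\lesssim K^{-M}$ for all $s,M$. Negligible terms are denoted by $\mathcal N$.

**Definition 2.1 (Bandwidth).** A moderate family belongs to $\mathcal B_\sigma$ if $f-\Pi_{K^{\sigma'}}f$ is negligible for every $\sigma'>\sigma$. For functions of a parameter $\lambda$, we write $f\in\mathcal B^1_\sigma$ if $f,\partial_\lambda f\in\mathcal B_\sigma$. We set $\|f\|^{(1)}_s:=\|f\|_s+\|\partial_\lambda f\|_s$, pointwise in $\lambda$.

**Lemma 2.2.** *If $f\in\mathcal B_\sigma$ and $\sigma'>\sigma$, then*

$$\|f\|_s\lesssim K^{\sigma's}\|f\|_0+\mathcal N.\tag{2.1}$$

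*Conversely, $f\in\mathcal B_\sigma$ if for each $\sigma'>\sigma$ there is $C$ with $\|f\|_s\lesssim K^{C+\sigma's}$ for all $s$. The classes $\mathcal B_\sigma$ and $\mathcal B_\sigma^1$ are stable under:*

- *products and derivatives;*
- *application of a smooth function to a family with values in a compact subset of its domain;*
- *composition with $X^{\pm1}$, if $X-\mathrm{Id}$ belongs to the class and is small in $C^1$.*

*Proof.* Estimate (2.1) is Bernstein's inequality, and the converse follows from the decay of Fourier coefficients. For the last two operations, (2.1) gives $\|f\|_s\lesssim K^{\sigma's}$ for bounded $f$, and $\|DX\|_s\lesssim K^{\sigma's}$. Hence, after dilating the variables by $K^{\sigma'}$, all derivatives of $X$ of positive order are bounded, and so are those of $X^{-1}$. The chain rule concludes the proof. ∎

### 2.2 The Beltrami operator

Let $\Sigma:=\mathbb T^2\times(-1,0)$. Fix a smooth $\chi(z)$ with $\chi(-1)=0$ and $\chi=1$ on $[-\frac12,0]$. Given a small profile $\zeta(\theta)$ and a diffeomorphism $X$ of $\mathbb T^2$ close to the identity, we parametrize the fluid domain by

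$$\Psi(\theta,z):=\big(\Gamma^{-1}X(\theta),\ hz+\chi(z)\zeta(X(\theta))\big),\qquad G:=\frac{D\Psi^TD\Psi}{\det D\Psi}.\tag{2.2}$$

The matrix $G$ is independent of $z$ for $z\ge-\frac12$. For $\zeta=0$, $X=\mathrm{Id}$ it is a constant matrix $G_0(\Gamma)$.

A field $u$ corresponds to $B:=\det(D\Psi)\,D\Psi^{-1}(u\circ\Psi)$, and $GB=D\Psi^T(u\circ\Psi)$. For a vector field $w$ on $\mathbb T^2$ we consider

$$
\operatorname{curl}(GB)=\alpha B,\quad\operatorname{div}B=0,\quad B_3|_{z=0}=\operatorname{div}w,\quad B_3|_{z=-1}=0,\quad\int_\Sigma B_H=-\langle w\rangle,\tag{2.3}
$$

and define

$$\mathcal K(G)w:=(GB)_H|_{z=0},\qquad |w|_*:=\|\operatorname{div}w\|_{H^{-1/2}}+|\langle w\rangle|.$$

We fix a matrix $\Gamma_*$ satisfying

$$|k(j)|^2\ne\alpha^2-(n\pi/h)^2\qquad\forall j\ne0,\ n\ge1.\tag{N1}$$

**Proposition 2.3 (Beltrami operator).** *There is an $L^\infty$-neighborhood $\mathcal U$ of $G_0(\Gamma_*)$, in the symmetric matrices, on which the following holds.*

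1. *Problem (2.3) has a unique solution $B\in L^2$. The map $G\mapsto\mathcal K(G)\in\mathcal L(H^{1/2},H^{-1/2})$ is smooth, and each of its derivatives is bounded. For smooth $G,w$, the field $B$ is smooth up to the boundary and depends smoothly on them.*
2. *The last four conditions in (2.3) are equivalent to $B=\operatorname{curl}A$, with $A_H=w^\perp$ at $z=0$ and $A_H=0$ at $z=-1$. Thus the problem is invariant under changes of variables, if $w^\perp$ is transformed as a 1-form.*
3. *For constant $\omega$, the operator $p\mapsto\omega\cdot\mathcal K(G)(p\omega)$ is symmetric. If $G=G_0(\Gamma)$, it multiplies $\mathbf e_j$, $j\neq0$, by $|\Gamma|\big(\rho(\Gamma^{-1}\omega,k(j))-1\big)$.*
4. *For $n=1,2$,*
$$|\langle d^n\mathcal K(G)[G_1,\dots,G_n]w,w'\rangle|\lesssim\|G_1\|_{L^\infty}\cdots\|G_n\|_{L^\infty}|w|_*|w'|_*.$$

The proof is in Appendix A. Problem (2.3) is covariant under translations in $\theta$. Hence $\partial_\theta^\gamma(\mathcal K(G)w)$ is a finite sum of terms

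$$d^n\mathcal K(G)[\partial_\theta^{\gamma_1}G,\dots,\partial_\theta^{\gamma_n}G]\,\partial_\theta^{\gamma_0}w,\qquad\gamma_0+\dots+\gamma_n=\gamma.\tag{2.4}$$

By Sobolev embedding, $(G,w)\mapsto\mathcal K(G)w$ is smooth in the $C^s$ scale, with a finite loss of derivatives. By (2.1), this map and its derivatives preserve $\mathcal B_\sigma$ and $\mathcal B^1_\sigma$. For $G$, membership in these classes is understood uniformly in $z$.

### 2.3 Pseudo-differential symbols

Let

$$N:=K^{21},\qquad R:=K^\sigma\ \text{ with }\sigma\in(20,21),\qquad\delta:=1/20.$$

The class $S^m$ consists of the families of functions on $\mathbb T^2\times\{R/4<|\xi|<4R\}$ such that

$$|\partial_\theta^\gamma\partial_\xi^{\gamma'}a|\lesssim R^{m+\delta|\gamma|-|\gamma'|}\qquad\forall\gamma,\gamma'.$$

By (2.1), bounded elements of $\mathcal B_1$ belong to $S^0$. A *formal symbol* is an asymptotic sum of symbols whose orders tend to $-\infty$, taken modulo order $-\infty$. Formal symbols form an associative algebra under

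$$a\#b:=\sum_\gamma\frac1{\gamma!}\,\partial_\xi^\gamma a\,(-\mathrm i\partial_\theta)^\gamma b.$$

If $a\in S^m$ and $b\in S^{m'}$, then $a\#b-ab\in S^{m+m'-1+\delta}$. Elliptic symbols are invertible. The symbol $\mathsf D:=\mathrm i\omega\cdot\xi$ satisfies $a\#\mathsf D=a\mathsf D$ and $[\mathsf D,a]=\partial_\omega a$. We quantize by $\mathrm{Op}(a)\mathbf e_j:=a(\theta,j)\mathbf e_j$.

**Proposition 2.4 (Symbol of the Beltrami operator).** *Let $G\in\mathcal U\cap\mathcal B_1$ be independent of $z$ for $z\ge-\frac12$. Let $\omega$ be bounded and set $Tp:=\omega\cdot\mathcal K(G)(p\omega)$. Then, for all $s$,*

$$|\langle T\mathbf e_j,\mathbf e_{j'}\rangle|\lesssim(1+|j|)^{1/2}(1+|j'|)^{1/2}\big(1+R^{-\delta}|j-j'|\big)^{-s}.\tag{2.5}$$

*There are a real symbol $\ell\in S^1$ with $\ell\gtrsim R$, and a formal symbol $n_1\in S^{-1+\delta}$, with the following property. For each $M$, every sufficiently long partial sum $t$ of $\ell^{-1}\mathsf D^2+n_1\mathsf D$ satisfies*

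$$\|T\mathbf e_j-t(\theta,j)\mathbf e_j\|_{H^{-1/2}}\lesssim R^{-M},\qquad R/4<|j|<4R.\tag{2.6}$$

This is also proved in Appendix A.

## 3 Non-degeneracy

On $\mathcal P$ we define

$$\omega_0:=\Gamma c,\qquad\phi:=\arg\omega_0,\qquad\mu:=\log\frac{|\omega_0|^3}{|\Gamma|\,|c|}.$$

**Definition 3.1.** A point of $\mathcal P$ is *non-degenerate* if it satisfies (N1) and:

- (N2) $\rho(c,k(j))\ne0$ for $j\notin\{0,\pm(1,0),\pm(0,1)\}$;
- (N3) $\nabla_c\rho(c,k_1)$ and $\nabla_c\rho(c,k_2)$ are linearly independent;
- (N4) $d\phi\wedge d\mu\neq0$.

**Lemma 3.2 (Non-degeneracy).** *Almost every point of $\mathcal P$ is non-degenerate.*

*Proof.* Rotate the axes so that $c=(v,0)$ with $v>0$. Write $k_i=r_i(1,t_i)/s_i$, where $s_i:=(1+t_i^2)^{1/2}$ and $t_1<t_2$. Equation (1.4) becomes

$$\kappa(r_i)=s_i^2v^{-2}-\alpha t_i.$$

So $(v,\arg c,t_1,t_2)$ are analytic coordinates on $\mathcal P$. Decreasing $v$ keeps a point in $\mathcal P$, and any compact set of pairs $t_1<t_2$ is admissible for small $v$. Hence $\mathcal P$ is connected.

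Each of the countably many conditions says that an analytic function does not vanish; in (N2) one first clears the denominator of $\kappa$. It therefore suffices to show that none of these functions is identically zero.

Let $v\to0$. Since $\kappa(r)=r+O(1/r)$ and $\kappa'(r)\to1$, we have $v^2k_i\to s_i(1,t_i)$, locally in $C^1$ with respect to $(t_1,t_2)$. In particular $|k(j)|\to\infty$ for $j\ne0$, which gives (N1). Also $v\nabla_c\rho(c,k_i)\to-2(1,t_i)$, which gives (N3).

At $t_1=0$, the limit of $\rho(c,k(j))$ vanishes exactly when

$$(j_1+j_2s_2)^4=j_1^2+2j_1j_2s_2+j_2^2s_2^4.$$

If this holds for all $s_2>1$, then $j_1^4=j_1^2$, $j_2^4=j_2^2$ and $j_1j_2=0$. This gives (N2).

Finally,

$$\tan\phi\to\frac{s_2}{s_1},\qquad e^\mu\to\frac{(s_1^2+s_2^2)^{3/2}}{s_1s_2(t_2-t_1)}.$$

At $(t_1,t_2)=(0,1)$ the limits satisfy $\partial_{t_1}\phi=0$, $\partial_{t_2}\phi\ne0$ and $\partial_{t_1}\mu\ne0$. This gives (N4). ∎

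## 4 Nash-Moser theorem

Fix a non-degenerate point, with matrix $\Gamma_*$. By (N3), near this point $\mathcal P$ is a graph $c=c_0(\Gamma)$. By (N4), we can complete $(\phi,\mu)$ to coordinates on a neighborhood of $\Gamma_*$. Let $\mathcal O$ be a small open box in these coordinates, centered at $\Gamma_*$, and let $\mathcal O_*\subset\mathcal O$ be a closed concentric box. Given $a_*\in(0,1)$, our parameters are

$$\lambda=(\Gamma,a)\in\Lambda:=\mathcal O\times(a_*/2,2)^2,\qquad\Lambda_*:=\mathcal O_*\times[a_*,1]^2.$$

Constants may depend on $a_*$, but $\mathcal O$ does not.

For a small profile $\zeta$, Proposition 2.3 with the constant field $w=-\Gamma m(c)/|\Gamma|$ and $X=\mathrm{Id}$ gives a unique $u$ that satisfies the flux condition and all of (1.1) except the Bernoulli condition. On the surface we set

$$V(\zeta,c):=\Gamma u_H,\qquad\mathcal J(\zeta,c):=\tfrac12|u|^2+\zeta.$$

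Both are smooth pointwise functions of $\Gamma$, $\zeta$, $\nabla\zeta$ and $\mathcal K(G)w$.

We rescale $\zeta=\varepsilon\eta$ and look for zeros $U=(\eta,c,Q,X,\omega)$ of $F=(F_1,F_2)$, where

$$F_1:=\varepsilon^{-1}\big(\mathcal J(\varepsilon\eta,c)-\tfrac12|c|^2\big)-Q,\qquad F_2:=\partial_\omega X-V(\varepsilon\eta,c)\circ X.\tag{4.1}$$

The equation $F_1=0$ is the Bernoulli condition. The equation $F_2=0$ says that $X$ straightens the surface flow.

We always take $\eta$ even with zero mean, and $X-\mathrm{Id}$ periodic and odd. Norms of $U$ refer to $X-\mathrm{Id}$. The rotation $(\theta,z)\mapsto(-\theta,z)$ shows that $\mathcal K(G)$ commutes with $\theta\mapsto-\theta$, so $F(U)$ is even.

Since $F_1+Q=\int_0^1d_\zeta\mathcal J(t\varepsilon\eta,c)[\eta]\,dt$, the map $F$ is smooth up to $\varepsilon=0$. By Section 2.2 it preserves $\mathcal B^1_\sigma$, uniformly in $\varepsilon$. At $\varepsilon=0$ it vanishes at

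$$U_0(\lambda):=\big(a_1\cos\theta_1+a_2\cos\theta_2,\ c_0(\Gamma),\ 0,\ \mathrm{Id},\ \Gamma c_0(\Gamma)\big).$$

We fix an integer $s_*\ge2$ so large that $F$, $G$ and the coefficients $\mathtt a,\mathtt b$ in (5.1) are $C^3$ functions of $(\varepsilon,\lambda,U)$, with values in $C^0$ and bounded derivatives, for $\|U-U_0\|_{s_*}$ small. A $C^1$ map $U(\lambda)$ on $\Lambda$, with the above symmetries, is *admissible* if

$$\|U-U_0\|^{(1)}_{s_*}\le\varepsilon^{1/2}.$$

**Theorem 4.1 (Nash-Moser).** *There is $\sigma_0>0$ such that, for all small $\varepsilon$, there are an admissible map $U_\infty$ and a compact set $\mathcal C\subset\Lambda_*$ with $|\Lambda_*\setminus\mathcal C|\lesssim\varepsilon^{\sigma_0}$ and the following property. For $\lambda\in\mathcal C$, $U_\infty(\lambda)$ is a $C^\infty$ zero of $F$, and its frequency $\omega$ is Diophantine.*

Theorem 4.1 is proved in Section 9.

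*Proof of Theorem 1.1.* Let $\tilde a(\Gamma,a)$ be the pair of coefficients of $\cos\theta_1,\cos\theta_2$ in $\eta_\infty$. For fixed $\Gamma$, the map $a\mapsto\tilde a$ is $O(\varepsilon^{1/2})$-close to the identity in $C^1$. Let $\mathcal A_\varepsilon(\Gamma)$ be the image of the slice of $\mathcal C$ over $\Gamma$. Then

$$\int_{\mathcal O_*}\big|[a_*,1]^2\setminus\mathcal A_\varepsilon(\Gamma)\big|\,d\Gamma\lesssim\varepsilon^{\sigma_0}+\varepsilon^{1/2}.$$

Summing over $\varepsilon=2^{-n}$, we see that the integrand tends to zero along this sequence for almost every $\Gamma$.

For $A\in\varepsilon\mathcal A_\varepsilon(\Gamma)$ we have a solution with $\|r\|_{C^2}\lesssim\varepsilon^{3/2}$ and $|c-c_0|\lesssim\varepsilon^{1/2}$. These give the stated bounds once $\varepsilon$ is small in terms of $a_*$. The union of the sets $\varepsilon\mathcal A_\varepsilon(\Gamma)$, over such $\varepsilon=2^{-n}$ and over $a_*=1/2,1/3,\dots$, has density one at the origin in the positive quadrant. Translating $\theta_i$ by $\pi$ changes the sign of $A_i$ and gives the other quadrants.

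By Lemma 3.2, countably many sets $\mathcal O_*$ parametrize almost all of $\mathcal P$. ∎

## 5 The linearized operator

Given $U$, let $\zeta=\varepsilon\eta$ and let $G$ be as in (2.2). Define

$$\mathtt a:=|\Gamma|\,\frac{\big(1+V\cdot\partial_\theta(V\cdot\partial_\theta\zeta)\big)\circ X}{\det DX},\qquad\mathtt b:=(\nabla_cF_1)\circ X,\qquad Pp:=\mathtt ap+\omega\cdot\mathcal K(G)(p\omega).\tag{5.1}$$

**Lemma 5.1.** *For a variation $\widehat U=(\hat\eta,\hat c,\widehat Q,\widehat X,\hat\omega)$, set*

$$p:=|\Gamma|^{-1}\det(DX)\,\hat\eta\circ X,\qquad y:=(DX)^{-1}\widehat X,\qquad\widetilde V:=\omega-(DX)^{-1}F_2(U),$$

*and let $\widehat V$ be the variation of $V(\varepsilon\eta,c)$. Then*

$$(dF_1\widehat U)\circ X=\mathtt ap+\widetilde V\cdot\mathcal K(G)(p\widetilde V)+\mathtt b\cdot\hat c-\widehat Q,\tag{5.2}$$

$$dF_2\widehat U=DX(\partial_\omega y+\hat\omega)-\widehat V\circ X+(DF_2)y.\tag{5.3}$$

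*Proof.* Formula (5.3) follows by substituting $\widehat X=DX\,y$ and differentiating $F_2$ in $\theta$.

For (5.2), work in the physical variables and let $v$ be the surface value of $u_H$. Let $u'$ be the variation of $u$ at a fixed point of space, when $\zeta$ varies by $\hat\zeta$ and $c$ is fixed. Then $u'$ is a divergence free Beltrami field, tangent to the bottom.

Put $\mathbf n:=(-\nabla\zeta,1)$. On the surface, $\operatorname{div}u=0$ gives $\partial_zu\cdot\mathbf n=-\operatorname{div}v$. Differentiating the kinematic condition and the flux condition, we obtain

$$u'\cdot\mathbf n=\operatorname{div}(\hat\zeta v),\qquad\int u'_H\,dx\,dz=-\int\hat\zeta v\,dx,$$

with integrals over one period. Thus $u'$ solves the physical form of (2.3) with $w=\hat\zeta v$. Moreover

$$d_\zeta\mathcal J[\hat\zeta]=(1+u\cdot\partial_zu)\hat\zeta+u\cdot u'.$$

Since $u\times\operatorname{curl}u=0$, we have $u\cdot\partial_zu=u\cdot\nabla u_3=v\cdot\nabla(v\cdot\nabla\zeta)$. Since $u$ is tangent to the surface, $u\cdot u'$ is the tangential trace of the 1-form $u'$ evaluated on $v$.

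Under $x=\Gamma^{-1}X(\theta)$, the field $v$ becomes $(DX)^{-1}V\circ X=\widetilde V$. For $\hat\zeta=\hat\eta$, the 1-form $(\hat\zeta v)^\perp$ becomes $(p\widetilde V)^\perp$. Item 2 of Proposition 2.3 now gives (5.2). ∎

We complete $P$ to the symmetric operator

$$\mathbf P(p,\hat c,\widehat Q):=\big(Pp+\mathtt b\cdot\hat c-\widehat Q,\ \langle\mathtt bp\rangle,\ -\langle p\rangle\big).$$

Let $\mathbf P_N$ be its compression to the space where $p$ is a real even trigonometric polynomial of degree at most $N$. We use the $L^2$ norm on this space.

## 6 Measure estimates

**Proposition 6.1 (Measure estimates).** *Let $U$ be admissible and $\varepsilon$ small. Outside a subset of $\Lambda_*$ of measure $O(1/K)$,*

$$|\omega\cdot j|\ge2K^{-1}|j|^{-2}\quad(0<|j|\le N),\qquad\|\mathbf P_N^{-1}\|\le N^3/2.\tag{6.1}$$

*Proof.* Write $\lambda=(\phi,\mu,\lambda')$. The angle $\tilde\phi:=\arg\omega(\lambda)$ is $O(\varepsilon^{1/2})$-close to $\phi$ in $C^1$. Hence $(\tilde\phi,\mu,\lambda')$ are coordinates, with Jacobian close to one. The first condition in (6.1) excludes values of $\tilde\phi$ of total measure $\lesssim K^{-1}\sum_{j\ne0}|j|^{-3}\lesssim K^{-1}$.

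The set $\Lambda_*$ is covered by curves in $\Lambda$ on which $\tilde\phi$ and $\lambda'$ are constant and $\mu$ ranges over an interval. We fix one of them and denote $d/d\mu$ by a prime. On this curve $e:=\omega/|\omega|$ is constant.

Let $\varpi$ be the Fourier multiplier with $\varpi_j^2:=1+(e\cdot j)^2/(1+|j|)$, acting as the identity on $(\hat c,\widehat Q)$. Put $\mathbf M:=\varpi^{-1}\mathbf P_N\varpi^{-1}$. We claim that, with $C$ independent of $N$,

$$\langle\mathbf M'Y,Y\rangle\le-C^{-1}\|Y\|^2+C\|\mathbf MY\|\,\|Y\|.\tag{6.2}$$

Define $\mathbf M_0$ in the same way as $\mathbf M$, with the same $\omega$, but replacing $\mathtt a$, $G$, $\mathtt b$ by

$$|\Gamma|,\qquad G_0(\Gamma),\qquad\sum_ia_i\nabla_c\rho(c_0,k_i)\cos\theta_i.$$

These replacements have size $O(\varepsilon^{1/2})$ in $C^0$, together with their derivatives along the curve. Since $|pe|_*\lesssim\|\varpi p\|_{L^2}$, item 4 of Proposition 2.3 gives

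$$\|\mathbf M-\mathbf M_0\|+\|\mathbf M'-\mathbf M_0'\|\lesssim\varepsilon^{1/2}.$$

So it suffices to prove (6.2) for $\mathbf M_0$, which we do block by block.

*High modes.* For $|j|>j_*$, the diagonal entry of $\mathbf M_0$ is $m_j=|\Gamma|\rho_j/\varpi_j^2$, where $\rho_j:=\rho(\Gamma^{-1}\omega,k(j))$. Let $\tau_j:=(\omega\cdot j)^2/|k(j)|$, so that $\varpi_j^2\simeq1+\tau_j$. By (1.4),

$$\rho_j=1-\tau_j+O(|j|^{-1/2}\varpi_j^2),\qquad\rho_j'=-\tau_j'+O(|j|^{-1/2}\varpi_j^2),\qquad|\tau_j'|\lesssim\tau_j.$$

If $\tau_j\notin[\frac12,2]$ and $j_*$ is large, then $|m_j|\gtrsim1$ and $|m_j'|\lesssim1$.

Otherwise $j/|j|=\pm e^\perp+O(|j|^{-1/2})$. Using $|\Gamma^Te^\perp|=|\Gamma|\,|\Gamma^{-1}e|$ and the definition of $\mu$, we get

$$\frac{\tau_j'}{\tau_j}=\Big(\log\frac{|\omega|^3}{|\Gamma|\,|\Gamma^{-1}\omega|}\Big)'+O(|j|^{-1/2})=1+O(\varepsilon^{1/2}+|j|^{-1/2}).$$

In both cases $m_j'\le-C^{-1}+C|m_j|$. This fixes $j_*$, uniformly for $\Gamma$ near $\Gamma_*$.

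*Low modes.* The remaining block has bounded derivative, so it is enough to show that it has a bounded inverse. It splits into three parts.

- The mode $j=0$ together with $\widehat Q$ gives a matrix of determinant $-1$.
- The modes $\cos\theta_1,\cos\theta_2$ together with $\hat c$ give a matrix $\left(\begin{smallmatrix}*&\mathsf B\\\mathsf B^T&0\end{smallmatrix}\right)$, where $\mathsf B$ is invertible by (N3) and $a_i\ge a_*/2$.
- The finitely many other entries are bounded away from zero by (N2), once $\mathcal O$ and $\varepsilon$ are small.

This proves (6.2).

The ordered eigenvalues of a $C^1$ family of symmetric matrices are locally Lipschitz. Almost everywhere, the derivative of each equals $\langle\mathbf M'Y,Y\rangle$ for a corresponding unit eigenvector $Y$ (see [K, Chapter II]). By (6.2), an eigenvalue decreases with speed at least $1/(2C)$ while its modulus is below $1/(2C^2)$. It therefore lies in $[-2N^{-3},2N^{-3}]$ only on an interval of length $O(N^{-3})$.

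There are $O(N^2)$ eigenvalues, and $\|\mathbf P_N^{-1}\|\le\|\mathbf M^{-1}\|$. Fubini's theorem concludes the proof. ∎

## 7 Reduction to constant coefficients

In Sections 7 and 8, a datum consists of a large $K$, a small $\varepsilon$, an admissible $U$ which is a trigonometric polynomial of degree at most $K$, and a point $\lambda$ at which

$$|\omega\cdot j|\ge K^{-1}|j|^{-2}\quad(0<|j|\le N),\qquad\|\mathbf P_N^{-1}\|\le N^3.\tag{7.1}$$

Then $U,G,\mathtt a,\mathtt b,F(U)\in\mathcal B_1^1$. Also $\mathtt a\in S^0$ and $\mathtt a\gtrsim1$.

**Proposition 7.1 (Almost commuting cut-off).** *For every $M$ there are symbols $E,\widetilde E$, of order independent of $M$, equal to $1$ for $|\xi|\le R/2$ and to $0$ for $|\xi|\ge2R$, such that*

$$\big\|\big(P\,\mathrm{Op}(E)-\mathrm{Op}(\widetilde E)P\big)\mathbf e_j\big\|_{H^{-1}}\lesssim R^{-M}\qquad\forall|j|\le N.\tag{7.2}$$

*Proof.* In Steps 1–3 we work with formal symbols. By Proposition 2.4, the symbol of $P$ is $n\#P_1$, where $n:=1/\ell$ and

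$$P_1=\mathsf D^2+b_1\#\mathsf D+b_0,\qquad b_1\in S^\delta,\qquad b_0-\mathtt a\ell\in S^\delta.$$

**Step 1. Decoupling.** We solve

$$\partial_\omega Z+Z\#Z+b_1\#Z+b_0=0.\tag{7.3}$$

The symbols $Z^0_\pm:=\pm\mathrm i(\mathtt a\ell)^{1/2}\in S^{1/2}$ solve (7.3) with an error of order $\frac12+\delta$. If an approximate solution has an error $\mathcal E\in S^m$ with $m\le\frac12+\delta$, adding $-\mathcal E/(2Z_\pm^0)$ lowers the order of the error to $m-\frac12+\delta$. Iterating gives formal solutions $Z_\pm\in Z^0_\pm+S^\delta$. Set

$$\mathbf A:=\begin{pmatrix}0&1\\-b_0&-b_1\end{pmatrix},\qquad\mathbf T:=\begin{pmatrix}1&1\\Z_+&Z_-\end{pmatrix}.$$

The matrix $\mathbf T$ is invertible because $Z_+-Z_-$ is elliptic. By (7.3),

$$(\mathsf D-\mathbf A)\#\mathbf T=\mathbf T\#\operatorname{diag}(\mathsf D-Z_+,\mathsf D-Z_-).\tag{7.4}$$

**Step 2. Elimination of the dependence on $\theta$.** Consider a scalar symbol $Z=\Omega(\xi)+\mathcal E$, with $\Omega\in S^{1/2}$ and $\mathcal E\in S^m$, $m\le\frac12$. Let

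$$S:=\partial_\omega^{-1}\Pi_N(\mathcal E-\langle\mathcal E\rangle).$$

By (7.1), $\|\partial_\omega^{-1}\Pi_N(f-\langle f\rangle)\|_0\lesssim K\|f\|_4$. Since $KR^{4\delta}\le R^{1/4}$, we have $S\in S^{m+1/4}$. Also $\partial_\omega S=\mathcal E-\langle\mathcal E\rangle$ modulo order $-\infty$.

The derivation $\operatorname{ad}_S:=[S,\cdot\,]$ lowers the order by $\frac7{10}-m\ge\frac15$. Hence $e^{-\operatorname{ad}_S}$ is a well defined automorphism of the algebra of formal symbols, and

$$e^{-\operatorname{ad}_S}(\mathsf D-Z)=\mathsf D-\Omega-\langle\mathcal E\rangle+\sum_{l\ge1}(-\operatorname{ad}_S)^l\Big(\frac{\partial_\omega S}{(l+1)!}-\frac Z{l!}\Big).$$

The last sum has order $m-\frac15$.

We iterate this step, starting from $Z_\pm$. As $m\to-\infty$, the compositions converge to automorphisms $\Phi_\pm$ such that

$$\Phi_\pm(\mathsf D-Z_\pm)=\mathsf D-\Omega_\pm(\xi).$$

**Step 3. The cut-off.** Let $q(\xi)$ be a smooth function of $\xi/R$, equal to $1$ for $|\xi|\le3R/4$ and to $0$ for $|\xi|\ge3R/2$. It commutes with $\mathsf D-\Omega_\pm(\xi)$. By Step 2 and (7.4),

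$$\Theta:=\mathbf T\#\operatorname{diag}(\Phi_+^{-1}q,\Phi_-^{-1}q)\#\mathbf T^{-1}$$

commutes with $\mathsf D-\mathbf A$. All the operations used are local in $\xi$. Thus $\Theta$ is the identity for $|\xi|<3R/4$ and vanishes for $|\xi|>3R/2$.

Apply the commutation relation to the column $(1,\mathsf D)^T$, and use $(\mathsf D-\mathbf A)\#(1,\mathsf D)^T=(0,P_1)^T$. Writing $(E,E_2)^T:=\Theta\#(1,\mathsf D)^T$, we find

$$\mathsf D\#E-E_2=\Theta_{12}\#P_1,\qquad b_0\#E+(\mathsf D+b_1)\#E_2=\Theta_{22}\#P_1.$$

Eliminating $E_2$ gives

$$(n\#P_1)\#E=\widetilde E\#(n\#P_1),\qquad\widetilde E:=n\#\big(\Theta_{22}+(\mathsf D+b_1)\#\Theta_{12}\big)\#n^{-1},\tag{7.5}$$

where $n^{-1}$ is the inverse for $\#$. Both $E$ and $\widetilde E$ equal $1$ for $|\xi|<3R/4$ and $0$ for $|\xi|>3R/2$.

**Step 4. Quantization.** Replace $E,\widetilde E$ by long partial sums. Using a partition of unity in $\xi/R$, make them exactly $1$ for $|\xi|\le R/2$ and $0$ for $|\xi|\ge2R$.

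The operator $P$ satisfies (2.5). For $|j|\le R/3$, the expression in (7.2) is $(1-\mathrm{Op}(\widetilde E))P\mathbf e_j$. For $3R\le|j|\le N$, it is $-\mathrm{Op}(\widetilde E)P\mathbf e_j$. In both cases it involves only matrix entries of $P$ with $|j-j'|\ge R/6$, so it is negligible.

Let $R/3<|j|<3R$. In each composition, expand the symbol of the right factor at $\xi=j$ in Fourier modes $j'$. The modes $|j'|>R^{1/2}$ contribute negligibly. For the others, $j+j'$ stays in the annulus, and by (2.6) we may replace $P$ by its symbol. Taylor's formula in $j'$ then gives the series defining $\#$, with a remainder $O(R^{C-(1-\delta)l})$ after $l$ terms. Hence (7.5) implies (7.2), provided all the partial sums are long enough. ∎

## 8 Approximate inverse

**Lemma 8.1 (Localization of the inverse).** *Let $f\in\mathcal B_{20}$ be real and even, and let $f'\in\mathbb R^3$ be moderate. If $(p,\hat c,\widehat Q)=\mathbf P_N^{-1}(\Pi_Nf,f')$, then $p\in\mathcal B_{20}$.*

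*Proof.* By (7.1) the solution is moderate. Hence $g:=f-\mathtt b\cdot\hat c+\widehat Q\in\mathcal B_{20}$, and $\Pi_N(Pp-g)=0$. Put $p_1:=\mathrm{Op}(E)p$. Below, $C$ does not depend on $M$.

Since $2R<N$, we have $\mathrm{Op}(\widetilde E)(Pp-g)=0$. Since $\sigma>20$, we have $\mathrm{Op}(\widetilde E)g=g+\mathcal N$. Thus (7.2) gives

$$\|Pp_1-g\|_{H^{-1}}\lesssim K^CR^{-M}.$$

The symbol $E$ has bandwidth $R^\delta$ in $\theta$. Therefore $p_1-\Pi_{3R}p_1$ and $\Pi_{R/4}(p-p_1)$ are negligible. The latter implies that $\langle\mathtt b(p-p_1)\rangle$ and $\langle p-p_1\rangle$ are negligible.

Let $p_2$ be the real even part of $\Pi_{3R}p_1$. The operator $P$ commutes with complex conjugation and with $\theta\mapsto-\theta$. We conclude that

$$\|\mathbf P_N(p-p_2,0,0)\|\lesssim K^CR^{-M}.$$

By (7.1), $\|p-\Pi_{3R}p\|_{L^2}\le\|p-p_2\|_{L^2}\lesssim K^CR^{-M}$. Now $M$ and $\sigma\in(20,21)$ are arbitrary, and $p$ has degree at most $N$. This proves the lemma. ∎

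**Proposition 8.2 (Approximate inverse).** *There are a linear operator $\mathcal T$ and an absolute constant $C_0$ with the following property. For every real even $f=(f_1,f_2)\in\mathcal B^1_{20}$, the variation $\mathcal Tf$ belongs to $\mathcal B^1_{20}$, has the symmetries of Section 4, and satisfies*

$$\|\mathcal Tf\|^{(1)}_{s_*}\lesssim K^{C_0}\|f\|_0^{(1)}+\mathcal N,\tag{8.1}$$

$$\|dF(U)\mathcal Tf-f\|^{(1)}_0\lesssim K^{C_0}\|F(U)\|_0^{(1)}\|f\|_0^{(1)}+\mathcal N.\tag{8.2}$$

*Proof.* We use the variables of Lemma 5.1. First set

$$Y=(p,\hat c,\widehat Q):=\mathbf P_N^{-1}(\Pi_N(f_1\circ X),0,0).$$

This determines $\hat\eta$, which has zero mean because $\langle p\rangle=0$, and then $\widehat V$. Next set

$$g:=(DX)^{-1}(f_2+\widehat V\circ X),\qquad\hat\omega:=\langle g\rangle,\qquad y:=\partial_\omega^{-1}\Pi_N(g-\hat\omega).$$

Since $g$ is even, $\widehat X=DX\,y$ is odd. This defines $\mathcal Tf$.

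Lemma 8.1 gives $p\in\mathcal B_{20}$. We apply it again to

$$\mathbf P_N\partial_\lambda Y=(\Pi_N\partial_\lambda(f_1\circ X),0,0)-(\partial_\lambda\mathbf P_N)Y,$$

and obtain $p\in\mathcal B^1_{20}$. By Section 2, $\hat\eta,g,y\in\mathcal B^1_{20}$ as well.

Each operation above, with its $\lambda$-derivative, loses a fixed power of $K$ and a fixed number of derivatives. By (2.1), the derivatives also cost a fixed power of $K$, up to negligible terms. This proves (8.1).

The functions $Pp+\mathtt b\cdot\hat c-\widehat Q-f_1\circ X$ and $\partial_\omega y+\hat\omega-g$ belong to $\mathcal B^1_{20}$ and have no modes $|j|\le N=K^{21}$. Hence they and their $\lambda$-derivatives are negligible.

By (5.2)–(5.3), the remaining errors are $(DF_2)y$ and the terms produced by replacing $\widetilde V$ with $\omega$. Each contains a factor linear in $F_2(U)\in\mathcal B^1_1$ and a factor linear in $\mathcal Tf$. Applying (2.1) to both factors gives (8.2), after enlarging $C_0$. ∎

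## 9 Proof of Theorem 4.1

One Newton step multiplies the bandwidth exponent by about twenty. We compensate for this by using the same approximate inverse many times.

**Lemma 9.1 (Iterative step).** *Let $\beta\ge4C_0+11$, and consider the data of Section 7 that satisfy $\|F(U)\|^{(1)}_0\le K^{-\beta}$. For large $K$ there is a correction $W$ of degree at most $N$, defined independently of $\beta$, such that*

$$\|W\|^{(1)}_{s_*}\lesssim K^{C_0-\beta},\qquad\|F(U+W)\|_0^{(1)}\lesssim K^{-23\beta}.$$

*The constants may depend on $\beta$.*

*Proof.* Define

$$W_0:=0,\qquad r_i:=F(U+W_i),\qquad W_{i+1}:=W_i-\mathcal Tr_i,\qquad 0\le i<44,$$

and $r_{44}:=F(U+W_{44})$. Suppose that $r_l\in\mathcal B^1_{20}$ and $\|r_l\|_0^{(1)}\lesssim K^{-\beta}$ for $l\le i$. Then $W_{i+1}\in\mathcal B^1_{20}$ and $\|W_{i+1}\|^{(1)}_{s_*}\lesssim K^{C_0-\beta}$. So $r_{i+1}$ is defined and belongs to $\mathcal B^1_{20}$. Moreover

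$$r_{i+1}=r_i-dF(U)\mathcal Tr_i-\int_0^1\big(dF(U+W_i-t\mathcal Tr_i)-dF(U)\big)\mathcal Tr_i\,dt.$$

By (8.1), (8.2) and the $C^3$ bounds on $F$,

$$\|r_{i+1}\|_0^{(1)}\lesssim K^{2C_0-\beta}\|r_i\|_0^{(1)}+\mathcal N\lesssim K^{-\beta/2}\|r_i\|^{(1)}_0+\mathcal N.$$

Hence $\|r_{44}\|^{(1)}_0\lesssim K^{-23\beta}$. We take $W:=\Pi_NW_{44}$, which differs negligibly from $W_{44}$, together with its $\lambda$-derivative. ∎

**The iteration.** Fix $\beta:=4(C_0+106)$ and set

$$K_0:=\varepsilon^{-1/(\beta+1)},\qquad K_{n+1}:=K_n^{21},\qquad d_n:=K_n^{-5},\qquad\mathcal C_0:=\Lambda_*.$$

For small $\varepsilon$ we construct decreasing compact sets $\mathcal C_n$ and admissible maps $U_n$, of degree at most $K_n$, such that

$$\|F(U_n)\|^{(1)}_0\le K_n^{-\beta}\quad\text{on the $d_n$-neighborhood of }\mathcal C_n,\tag{9.1}$$

$$\|U_{n+1}-U_n\|^{(1)}_{s_*}\le K_n^{-3\beta/4}\quad\text{on }\Lambda.\tag{9.2}$$

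For $n=0$, (9.1) holds because $\|F(U_0)\|_0^{(1)}\lesssim\varepsilon=K_0^{-\beta-1}$.

Given $U_n$, let $\mathcal C_{n+1}$ be the set of points of $\mathcal C_n$ at which (6.1) holds, with $K=K_n$ and $N=K_{n+1}$. We have $|\partial_\lambda\omega|\lesssim1$ and $\|\partial_\lambda\mathbf P_N\|\lesssim N$. Hence (7.1) holds on the $2d_{n+1}$-neighborhood of $\mathcal C_{n+1}$, and so does (9.1). Lemma 9.1 gives a $C^1$ correction $W$ there.

Choose a cut-off $\chi_n(\lambda)$ supported in this neighborhood, equal to one on the $d_{n+1}$-neighborhood, with $|\nabla\chi_n|\lesssim N^5=K_n^{105}$. Put $U_{n+1}:=U_n+\chi_nW$. Then

$$\|U_{n+1}-U_n\|_{s_*}^{(1)}\lesssim K_n^{105+C_0-\beta},$$

which gives (9.2). Since $\sum_nK_n^{-3\beta/4}\le\varepsilon^{1/2}$, the map $U_{n+1}$ is admissible. Since $23\beta>21(\beta+1)$, (9.1) holds at step $n+1$.

**Conclusion.** By (9.2), $U_n$ converges to an admissible map $U_\infty$. By (9.1), $F(U_\infty)=0$ on $\mathcal C:=\bigcap_n\mathcal C_n$. Proposition 6.1 gives

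$$|\Lambda_*\setminus\mathcal C|\lesssim\sum_nK_n^{-1}\lesssim\varepsilon^{1/(\beta+1)}.$$

Fix $\varepsilon$ and $\lambda\in\mathcal C$. Suppose that $\|F(U_n)\|_0^{(1)}\le K_n^{-\beta'}$ for all large $n$, with $\beta'\ge\beta$. Lemma 9.1, applied with $\beta'$, gives the same bound with $\beta'+1$ for all large $n$. So the residuals, and hence the corrections, decay faster than any power of $K_n$. The $n$-th correction has degree at most $K_n^{21}$. Therefore $U_n(\lambda)$ converges in every $C^s$.

Finally, given $j\ne0$, take the least $n$ with $|j|\le K_{n+1}$. Then $K_n\le K_0|j|$. By (6.1) and (9.2),

$$|\omega_\infty\cdot j|\ge K_n^{-1}|j|^{-2}\ge K_0^{-1}|j|^{-3}.$$

This completes the proof of Theorem 4.1. ∎

## Appendix A. The Beltrami operator

*Proof of Proposition 2.3.* Let $\mathcal X$ be the space of divergence free fields $B\in L^2(\Sigma)$ with $B_3=0$ on $\partial\Sigma$ and $\int_\Sigma B_H=0$.

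For $B\in\mathcal X$, extend $B_H$ evenly and $B_3$ oddly across the boundaries. This gives a divergence free field with zero mean on a three-dimensional torus. The potential $A_B:=\operatorname{curl}(-\Delta)^{-1}B$ satisfies

$$\operatorname{curl}A_B=B,\qquad(A_B)_H=0\text{ on }\partial\Sigma,\qquad\|A_B\|_{H^1}\lesssim\|B\|_{L^2}.$$

If $A_H=w^\perp$ at the top and $A_H=0$ at the bottom, then $\operatorname{curl}A$ satisfies the last four conditions in (2.3). Two fields satisfying these conditions differ by an element of $\mathcal X$. This proves item 2.

The same four conditions are satisfied by a field $B_w$, the sum of a harmonic gradient and a constant, with $\|B_w\|_{L^2}\lesssim|w|_*$. For $B\in B_w+\mathcal X$, the equation $\operatorname{curl}(GB)=\alpha B$ is equivalent to

$$\int_\Sigma GB\cdot B'-\alpha B\cdot A_{B'}=0\qquad\forall B'\in\mathcal X.\tag{A.1}$$

Indeed, a test field $A'$ differs from $A_{\operatorname{curl}A'}$ by the gradient of a function that is constant on each boundary component. Such gradients are orthogonal to $B$.

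On $\mathcal X$, the form (A.1) is a compact perturbation of a coercive form. We compute its kernel in the flat case, in physical variables. A mode $k\ne0$ satisfies

$$u_3''=(|k|^2-\alpha^2)u_3,\qquad\mathrm ik\cdot u_H=-u_3',\qquad\mathrm ik^\perp\cdot u_H=\alpha u_3.\tag{A.2}$$

With zero boundary values, it vanishes by (N1). The mode $k=0$ is laminar with zero flux, and vanishes by (1.2). So the form is invertible at $G_0(\Gamma_*)$. By a Neumann series, $B$ is analytic in $G$ on a neighborhood $\mathcal U$. It is $O(|w|_*)$ in $L^2$, and so is each of its $G$-derivatives.

Let $A'\in H^1$ have horizontal traces $w'^\perp$ at the top and $0$ at the bottom. Green's formula gives

$$\langle\mathcal K(G)w,w'\rangle=-\int_\Sigma GB\cdot\operatorname{curl}A'-\alpha B\cdot A'.\tag{A.3}$$

This proves the smoothness of $\mathcal K$. Translation covariance gives regularity of $B$ in $\theta$. The equations express the $z$-derivatives of $(GB)_H$ and $B_3$ through $\theta$-derivatives, and these three components determine $B$. Item 1 follows.

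Now let $B'=\operatorname{curl}A'$ be the solution with datum $w'$. By (A.3),

$$\langle\mathcal Kw,w'\rangle-\langle\mathcal Kw',w\rangle=\alpha\int_\Sigma\operatorname{div}(A\times A')=\alpha\langle\det(w,w')\rangle,$$

which vanishes when $w$ and $w'$ are parallel. In the flat case, (A.2) with $u_3=f$ at the top and $u_3=0$ at the bottom gives $u_H=\mathrm i(\kappa k-\alpha k^\perp)f/|k|^2$ at the top. Taking $f=\mathrm i\,c\cdot k$ completes item 3.

Differentiate (A.3) in $G$, keeping $A'$ fixed. The variation of $B$ lies in $\mathcal X$, so its contribution vanishes by the equation for $B'$. Therefore

$$\langle d\mathcal K(G)[G_1]w,w'\rangle=-\int_\Sigma G_1B\cdot B'.$$

This formula and its derivative give item 4. ∎

*Proof of Proposition 2.4.* By (2.4) and (2.1), an $s$-fold commutator of $T$ with derivatives $\partial_{\theta_i}$ has norm $O(R^{\delta s})$ from $H^{1/2}$ to $H^{-1/2}$. This proves (2.5).

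For (2.6) we construct a boundary layer. Let $H:=G^{-1}|_{z=0}$, and define

$$\ell:=\big(H_{33}\,H_{HH}\xi\cdot\xi-(H_{3H}\cdot\xi)^2\big)^{1/2},\qquad\nu:=\frac{\ell-\mathrm iH_{3H}\cdot\xi}{H_{33}},$$

where $H_{HH}$ is the horizontal block and $H_{3H}:=(H_{31},H_{32})$. Then $\operatorname{Re}\nu\gtrsim R$.

Let $\mathcal W^m$ be the space of finite sums $e^{\nu z}\sum_l(Rz)^lg_l$, with $g_l\in S^m$, on $z\le0$. The operations $\partial_z$, $\partial_\theta$ and $\int_{-\infty}^z$ change the order by $1$, $\delta$ and $-1$ respectively. Below, all differential operators are conjugated by $e^{\mathrm i\xi\cdot\theta}$, so that $\nabla=(\partial_\theta+\mathrm i\xi,\partial_z)$.

The operator $\mathcal If:=\int_{-\infty}^z(f_2,-f_1,0)$ satisfies $\operatorname{curl}\mathcal If=f$ when $\operatorname{div}f=0$. Hence the formal sum

$$v:=\sum_{l\ge0}(\alpha\,\mathcal IH)^l\,\nabla\varphi$$

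solves $\operatorname{curl}v=\alpha Hv$, provided that $\operatorname{div}Hv=0$. We impose this condition together with $(Hv)_3|_{z=0}=1$.

For $\varphi\in\mathcal W^m$, these two expressions are

$$H_{33}\Big(\partial_z-\nu+\frac{2\ell}{H_{33}}\Big)(\partial_z-\nu)\varphi\pmod{\mathcal W^{m+1+\delta}},\qquad\big(H_{33}(\partial_z-\nu)+\ell\big)\varphi\big|_{z=0}\pmod{S^{m+\delta}}.$$

The leading system is solvable in $\mathcal W^m$ for any right-hand side in $\mathcal W^{m+2}\times S^{m+1}$. To solve it, invert $\partial_z+2\ell/H_{33}$ on polynomials, integrate once, and adjust the constant term. Starting from $e^{\nu z}/\ell\in\mathcal W^{-1}$, we obtain a formal solution in which each correction gains $1-\delta$. Its trace satisfies

$$\omega\cdot v_H|_{z=0}=\ell^{-1}\mathsf D+n_1,\qquad n_1\in S^{-1+\delta}.$$

Truncate the series, set $\xi=j$, multiply by $\mathbf e_j$, and cut off smoothly inside $z>-\frac12$. The resulting field $B^{\mathrm{app}}:=Hv$ solves the problem with normal trace $\mathbf e_j$ and zero flux, up to errors $O(R^{-M})$ in $C^0$. The flux error is small because $\mathbf e_j$ oscillates on the scale $R$, while its amplitude varies on the scale $R^\delta$.

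Subtracting a gradient and a constant, of size $O(R^{-M})$ in $L^2$, restores the divergence, boundary and flux conditions exactly. The difference from the exact solution $B$ then lies in $\mathcal X$ and satisfies (A.1) up to $O(R^{-M})$. Hence $G(B^{\mathrm{app}}-B)$ and its curl are $O(R^{-M})$ in $L^2$. Its tangential trace is therefore $O(R^{-M})$ in $H^{-1/2}$.

Finally, $w=\mathbf e_j\omega$ has zero mean and $\operatorname{div}w=\mathrm i(\omega\cdot j)\mathbf e_j$. Multiplying by $\mathrm i\omega\cdot j$ gives (2.6), since $M$ is arbitrary. ∎
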